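\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\Ra}{\mathcal R}
\newcommand{\Ea}{\mathcal E}
\newcommand{\Sa}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The $K$ property for general Bernoulli shifts]{On the $K$ property for general non singular Bernoulli shifts and the questions of Krengel and Weiss}
\author{Claude}
\date{Autonomous unpublished manuscript}

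\begin{abstract}
We prove that every conservative non singular Bernoulli shift, on any standard alphabet, is a $K$-transformation, and that its Maharam extension is $K$ whenever it is ergodic. No stationarity or boundedness of the marginals is assumed. On a finite alphabet, either the measure is equivalent to a stationary product measure or the Maharam extension is $K$. On general alphabets, the associated flows which occur are exactly the Poisson flows.
\end{abstract}

\maketitle

\section{Introduction}

Every invertible non singular transformation $T$ has a canonical infinite measure preserving extension $\tilde T$, its Maharam extension. The ergodic components of $\tilde T$ carry Krieger's associated flow, and $T$ is of type ${\rm III}_1$ when there is only one component. In this paper $T$ is the shift on $A^{\ZZ}$ with a product measure $\prod P_k$, and we assume only that it is conservative. We show that $T$ is $K$ in the sense of Silva and Thieullen \cite{ST}, and that $\tilde T$ has an exhaustive $\sigma$-algebra whose tail consists of the invariant sets. Thus $\tilde T$ is $K$ as soon as it is ergodic. We then describe the shifts for which it is not ergodic.

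The first examples of such shifts without an invariant probability are due to Krengel \cite{Kre} and Hamachi \cite{Ham}. Krengel asked whether type ${\rm II}_\infty$ can occur, and Weiss asked about type ${\rm III}_\lambda$ with $\lambda\ne1$. Kosloff \cite{Kos} treated two symbols with $P_k=(\frac12,\frac12)$ for all $k\le0$. He proved that a conservative shift of this kind is either of type ${\rm II}_1$ or has a $K$ Maharam extension. Danilenko and Lema\'nczyk \cite{DL} extended this to all \emph{half stationary} measures on two symbols, those for which $P_k$ is constant for $k\le0$. To our knowledge, the $K$ property has been available only under half stationarity.

More is known about the type. For arbitrary marginals on two symbols, Bj\"orklund, Kosloff and Vaes \cite{BKV} proved the dichotomy between ${\rm II}_1$ and ${\rm III}_1$, except when the marginals converge to a point mass. In that case, which does occur \cite[Theorem E]{BV1}, they obtained type ${\rm III}$ and left the subtype open. We prove the dichotomy on every finite alphabet, with no exceptional case.

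On infinite alphabets the other types appear, by work of Kosloff and Soo \cite{KS1} and of Berendschot and Vaes \cite{BV1}. In \cite{BV2} the latter authors settled ergodicity and gave criteria for the type on any alphabet. They also showed that the associated flow is always infinitely divisible and that every Poisson flow occurs, and they speculated that these two classes of flows coincide. We prove that the associated flow is always a Poisson flow. This determines which flows, and hence which orbit equivalence classes, come from Bernoulli shifts. We do not decide whether every infinitely divisible flow is Poisson.

Without half stationarity the Radon--Nikodym derivative depends on the whole sequence, so the usual one sided factor cannot be used. We build another one by forgetting the order of the symbols inside certain blocks. The blocks are cut out by a hierarchy of markers in the manner of Keane and Smorodinsky \cite{KeS}. Kosloff and Soo \cite{KS2} observed that the order inside marked blocks of length two is equivalent to fair coin tossing. We use blocks of all lengths, and forget the order in a long block only when it lies very far to the left. These delays, which resemble those in the construction of perfect partitions by Rokhlin and Sinai \cite{RS}, keep the total Hellinger cost finite. The resulting tail relation is that of all finite permutations. The comparison of the shift with this relation follows the strategy of \cite{BKV,BV1,BV2}.

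For the second part we move a single symbol to a distant site and slide the symbols in between by one step. This shows that the marginals of a conservative shift which is not of type ${\rm III}_1$ converge, in a dominated way, to an equivalent probability. The associated flow is then the tail boundary of a random walk, to which Poisson approximation applies.

\section{Preliminaries}

\subsection{Non singular transformations and the $K$ property}

Equalities of sets and $\sigma$-algebras are understood modulo null sets. For an invertible non singular transformation $V$ of a standard space $(X,\BB,\mu)$ write $V'=d(\mu\circ V)/d\mu$. If $\mu$ is finite and $V$ is conservative, Hopf's criterion \cite[Prop.~1.3.1]{Aa} gives
\begin{equation}\label{eq:hopf}
\sum_{n\ge1}(V^{n})'=\sum_{n\ge1}(V^{-n})'=\infty\quad\text{a.e.}
\end{equation}
The series of the square roots then diverge as well.

A $\sigma$-algebra $\FF$ is \emph{exhaustive} if $V^{-1}\FF\subset\FF$ and $\bigvee_nV^n\FF=\BB$. Its \emph{tail} is $\bigcap_nV^{-n}\FF$. We call $V$ a \emph{non singular $K$-transformation} \cite{ST} if there are a probability $Q\sim\mu$ and an exhaustive $\FF$ with trivial tail such that $d(Q\circ V)/dQ$ is $\FF$-measurable. A transformation preserving a $\sigma$-finite measure is $K$ \cite{Par} if it has an exhaustive $\sigma$-algebra with trivial tail on which that measure is $\sigma$-finite. A conservative $K$-transformation is ergodic \cite{Par,ST}.

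\subsection{The Maharam extension and the associated flow}

The Maharam extension
\[
\tilde V(x,t)=(Vx,\;t+\log V'(x))
\]
preserves $d\mu\,e^{-t}dt$. By Maharam's theorem it is conservative if $V$ is. The map $V\mapsto\tilde V$ is a homomorphism. Replacing $\mu$ by $Q\sim\mu$ conjugates all the $\tilde V$ by the measure preserving map $(x,t)\mapsto(x,t+\log\frac{dQ}{d\mu}(x))$.

Write $\II(\tilde V)$ for the $\sigma$-algebra of $\tilde V$-invariant sets. For a countable non singular equivalence relation $\Ra$, let $\II(\tilde\Ra)$ be the intersection of the $\II(\tilde V)$ over all $V$ whose graph lies in $\Ra$.

If $V$ is ergodic, translation in $t$ acts ergodically on $\II(\tilde V)$. This action is the \emph{associated flow}, and $V$ is of type ${\rm III}_1$ if it is trivial. Otherwise the numbers $r$ which act as the identity form a discrete subgroup of $\RR$, the \emph{kernel} of the flow.

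Call a function $F(x,t)$ \emph{regular} if it is bounded and Lipschitz in $t$, uniformly in $x$. Convolution in $t$ shows that each of the invariant $\sigma$-algebras above is generated by regular invariant functions. For these functions the invariance identity holds for a.e.\ $x$ and all $t$.

\subsection{Random walks and Poisson flows}

Let $\xi_1,\xi_2,\dots$ be independent real random variables and $S_n=\xi_1+\dots+\xi_n$. Start the walk $t+S_n$ from an independent point $t$ whose law is equivalent to Lebesgue measure. Translation in $t$ acts on the tail $\sigma$-algebra of the walk, and this action is the \emph{tail boundary flow} \cite{CW}. The bounded tail functions are the limits $\lim h_n(t+S_n)$, where $(h_n)$ is uniformly bounded and \emph{harmonic}, that is, $h_n(t)=\EE h_{n+1}(t+\xi_{n+1})$. The flow is unchanged if the steps are reordered, shifted by constants, or grouped in finite blocks.

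\begin{fact}[{\cite[Prop.~3.2]{BV2}}]\label{fact:stable}
If for each $n$ the steps $\xi_n$ and $\xi_n'$ of two walks can be coupled so that $\sum_n\EE\min\{1,(\xi_n-\xi_n')^2\}<\infty$, then the tail boundary flows are isomorphic.
\end{fact}

This applies in particular when the total variation distances between the steps are summable. A \emph{Poisson flow} \cite{BV2} is the tail boundary flow of a walk with compound Poisson steps. The trivial flow is one: take identically distributed compound Poisson steps with jumps uniform on $[0,1]$.

\subsection{The Hellinger distance}

For probabilities $Q_1,Q_2$ with densities $q_1,q_2$ put
\[
d(Q_1,Q_2)=\int(\sqrt{q_1}-\sqrt{q_2})^2,\qquad \rho(Q_1,Q_2)=\int\sqrt{q_1q_2}=1-\tfrac12d(Q_1,Q_2).
\]
The metric $\sqrt d$ is uniformly equivalent to the total variation metric. On product measures $\rho$ is multiplicative, so $d$ is subadditive. By Kakutani's theorem \cite{Kak}, two product measures with equivalent marginals are equivalent if and only if the values of $d$ on corresponding marginals are summable.

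\section{General Bernoulli shifts}

\subsection{Non singular Bernoulli shifts}

Let $A$ be a standard Borel space, $X=A^\ZZ$, $P=\prod_{k\in\ZZ}P_k$ and $(Tx)_k=x_{k+1}$. We always assume that $P_0$ is not a point mass and that $T$ is non singular. The latter means that the $P_k$ are equivalent and
\[
\sum_k\delta_k^2<\infty,\qquad\text{where }\delta_k=d(P_k,P_{k+1})^{1/2}.
\]
Fix positive finite Borel versions of $f_k=dP_k/dP_0$, and put $D(n)=\sum_kd(P_k,P_{k+n})$.

A permutation $\pi$ of $\ZZ$ acts by $(\pi x)_{\pi(k)}=x_k$, so that $P\circ\pi=\prod_kP_{\pi(k)}$. The shift is the action of $k\mapsto k-1$. A finite permutation is non singular, with
\[
\pi'(x)=\prod_k\frac{f_{\pi(k)}(x_k)}{f_k(x_k)}.
\]
Let $\Sa$ be the orbit relation of the group of finite permutations.

\begin{lem}\label{lem:rec}
Let $T$ be conservative.
\begin{enumerate}
\item If $C$ is a cylinder of positive measure, then for a.e.\ $x$ the set $\{n:T^nx\in C\}$ is unbounded in both directions.
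\item There are $k_i\to-\infty$ and $l_i\to\infty$ with $d(P_{k_i},P_{l_i})\to0$.
\item $T$ is ergodic.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq:hopf}, $\sum_{n\ge1}P(T^{\pm n}C)=\infty$. If $C$ depends on $\ell$ consecutive coordinates, the sum diverges along some residue class modulo $\ell$. The corresponding events are independent, so the Borel--Cantelli lemma applies.

(2) Otherwise there are $c>0$ and $N$ with $d(P_k,P_l)\ge c$ whenever $k\le-N$ and $l\ge N$. Then $D(n)\ge c(n-2N)$, and $\int\sqrt{(T^{-n})'}\,dP\le e^{-D(n)/2}$ is summable. This contradicts \eqref{eq:hopf}.

(3) An atom of $P$ would be a periodic point, which (1) excludes. A conservative non singular Bernoulli shift with a non atomic measure is ergodic by \cite[Theorem A]{BV2}.
\end{proof}

\begin{lem}\label{lem:far}
For $N\ge1$ let $\kappa_N$ be a finite measure on $\{(x,y)\in X^2:x_k=y_k\text{ for }|k|\le N\}$. Suppose that the marginals of the $\kappa_N$ have uniformly integrable densities with respect to $P$. Then for every bounded measurable $G$,
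\[
\int|G(x)-G(y)|\,d\kappa_N\to0.
\]
If the density of the first marginal of $\kappa_N$ depends only on the coordinates outside $[-N,N]$, then also $\int G(x)\,d\kappa_N-\kappa_N(X^2)\int G\,dP\to0$.
\end{lem}

\begin{proof}
Both quantities vanish for large $N$ if $G$ depends on finitely many coordinates. Approximate a general $G$ boundedly in measure by such functions and use uniform integrability.
\end{proof}

\subsection{Statement of the main theorems and their consequences}

\begin{thm}\label{thm:K}
Let $(X,\BB,P,T)$ be a conservative non singular Bernoulli shift. There are a probability $Q\sim P$ and an exhaustive $\sigma$-algebra $\FF$ with trivial tail such that $d(Q\circ T)/dQ$ is $\FF$-measurable. In the Maharam extension formed with $Q$, the $\sigma$-algebra $\tilde\FF=\FF\otimes\BB_\RR$ is exhaustive and
\[
\bigcap_{n\ge0}\tilde T^{-n}\tilde\FF=\II(\tilde T).
\]
In particular $T$ is a non singular $K$-transformation, and $\tilde T$ is a $K$-transformation if and only if $T$ is of type ${\rm III}_1$.
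\end{thm}

\begin{thm}\label{thm:flow}
Let $(X,\BB,P,T)$ be a conservative non singular Bernoulli shift which is not of type ${\rm III}_1$.
\begin{enumerate}
\item There is a probability $\nu\sim P_0$ such that $dP_n/d\nu\to1$ a.e.\ as $|n|\to\infty$, and $\sup_ndP_n/d\nu\in L^1(\nu)$.
\item The associated flow is the tail boundary flow of the steps $\xi_n=-\log\frac{dP_n}{d\nu}(x_n)$, $n\in\ZZ$, and it is a Poisson flow.
\item If the convergence in (1) is uniform, then $P\sim\nu^\ZZ$.
\end{enumerate}
\end{thm}

The first consequence is the main theorem of \cite{Kos}, freed of half stationarity.

\begin{cor}\label{cor:finite}
Let $T$ be a conservative non singular Bernoulli shift on a finite alphabet. Either $P$ is equivalent to a stationary product measure, or $T$ is of type ${\rm III}_1$ and its Maharam extension is a $K$-transformation.
\end{cor}

\begin{proof}
Discard the null symbols. If $T$ is not of type ${\rm III}_1$, the convergence in Theorem \ref{thm:flow}(1) is uniform, so $P\sim\nu^\ZZ$. Otherwise apply Theorem \ref{thm:K}.
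\end{proof}

\begin{cor}\label{cor:flows}
An ergodic flow is the associated flow of a conservative non singular Bernoulli shift if and only if it is a Poisson flow.
\end{cor}

\begin{proof}
Necessity is Theorem \ref{thm:flow}(2), since the trivial flow is Poisson. Conversely, by \cite[Theorem B]{BV2} every Poisson flow is the associated flow of a weakly mixing, hence conservative, non singular Bernoulli shift on a countable alphabet.
\end{proof}

For the rest of this section $T$ is conservative.

\subsection{The proof of Theorem \ref{thm:K}}

The main step is to exhaust $\Sa$ by the translates of a relation which has an invariant probability.

\begin{prop}\label{prop:rel}
There are an increasing sequence of equivalence relations $\Ra_n\subset\Sa$, $n\in\ZZ$, and a probability $Q\sim P$ such that
\begin{enumerate}
\item $(x,y)\in\Ra_{n+1}$ if and only if $(Tx,Ty)\in\Ra_n$;
\item if $(x,y)\in\Ra_0$, then $x_k=y_k$ for all $k\ge0$;
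\item $\bigcup_n\Ra_n=\Sa$ on a conull set;
\item $Q$ is $\Ra_0$-invariant.
\end{enumerate}
\end{prop}

Fix a Borel set $A_1\subset A$ with $0<P_0(A_1)<1$. Define the \emph{rank} of the site $k$ by
\[
r_k(x)=\begin{cases}\min\{i\ge1:x_{k+i}\in A_1\},&x_k\in A_1,\\0,&x_k\notin A_1.\end{cases}
\]
For $j\ge1$, a \emph{$j$-marker} is a site of rank at least $j$. A \emph{$j$-gap} is an integer interval $[k,l)$, where $k<l$ are consecutive $j$-markers. We restrict to the set of $x$ for which all ranks are finite and, for every $j$, the $j$-markers are unbounded in both directions. This set is invariant under $T$ and $\Sa$, and it is conull by Lemma \ref{lem:rec}(1).

For $j\ge1$ and $I=[k,l)$ define a finite equivalence relation $\Ea(j,I)$ as follows. Distinct points $x,y$ are related if $y$ is obtained from $x$ by permuting the coordinates in $I$, the interval $I$ is a $j$-gap of both points, and $r_k(x)=r_k(y)$. Both points then have symbols of $A_1$ at $k$ and $l$, so
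\begin{equation}\label{eq:rank}
r_m(x)=r_m(y)\ \text{ for }m\notin(k,l),\qquad r_m(x),\,r_m(y)<j\ \text{ for }m\in(k,l).
\end{equation}
Writing $[x]$ for the $\Ea(j,I)$-class of $x$, define an operator on $L^2(P)$ by
\[
\Pi_{j,I}\,g(x)=\frac1{\#[x]}\sum_{y\in[x]}g(y)\prod_{m\in I}\sqrt{\frac{f_m(y_m)}{f_m(x_m)}}.
\]

\begin{lem}\label{lem:proj}
The $\Pi_{j,I}$ are commuting orthogonal projections. If $\Pi_{j,I}\,g=g$, then the measure $|g|^2P$ is $\Ea(j,I)$-invariant. Moreover
\begin{equation}\label{eq:cost}
\|1-\Pi_{j,I}1\|_2^2\le|I|^2\sum_{m\in I}\delta_m^2.
\end{equation}
\end{lem}

\begin{proof}
Let $I=[k,l)$, and let $P^I$ be obtained from $P$ by replacing all the marginals in $I$ by $P_k$. This measure is $\Ea(j,I)$-invariant, so averaging over classes is an orthogonal projection of $L^2(P^I)$. Multiplication by $\varphi=\sqrt{dP^I/dP}$ is a unitary from $L^2(P^I)$ to $L^2(P)$ which carries this projection to $\Pi_{j,I}$. Hence $\Pi_{j,I}$ is the orthogonal projection onto the functions $g$ for which $g/\varphi$ is constant on classes. For such $g$ the measure $|g|^2P=|g/\varphi|^2P^I$ is invariant. Since $\varphi$ is in the range,
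\[
\|1-\Pi_{j,I}1\|_2^2\le\|1-\varphi\|_2^2\le\sum_{m\in I}d(P_m,P_k)\le|I|\Big(\sum_{m\in I}\delta_m\Big)^2,
\]
which gives \eqref{eq:cost}.

Now let $i\le j$, let $I'$ be an interval, and let $Y$ be the set on which $I$ is a $j$-gap. By \eqref{eq:rank}, $Y$ is invariant under both $\Ea(i,I')$ and $\Ea(j,I)$. Outside $Y$ the operator $\Pi_{j,I}$ is the identity, so it suffices to check commutation on $Y$. There the sites $k$ and $l$ are $i$-markers, and we distinguish three cases.

If $I'\subset I$, then $\Ea(i,I')\subset\Ea(j,I)$ on $Y$ by \eqref{eq:rank}, so the ranges of the two projections are nested. If $I'$ meets $I$ and is not contained in it, then $I'$ is not an $i$-gap of any point of $Y$, so $\Pi_{i,I'}$ is the identity there.

Finally let $I'$ be disjoint from $I$. By \eqref{eq:rank} the set $Y'$ on which $I'$ is an $i$-gap is also invariant under both relations, and we may restrict to $Y\cap Y'$. On this set the permitted rearrangements of $x|_I$ depend only on $x|_I$, and those of $x|_{I'}$ depend only on $x|_{I'}$. The two operators thus act on separate coordinates and commute.
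\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rel}]
Choose lengths $\ell_j$, and then delays $b_j\in\NN$, such that
\[
P(\text{the $j$-gap containing $0$ is longer than }\ell_j)\le2^{-j},\qquad \ell_j^4\sum_{m<-b_j}\delta_m^2\le2^{-j}.
\]
Put
\[
\JJ_n=\{(j,I):\ j\ge1,\ |I|\le\ell_j,\ I\subset(-\infty,n-b_j)\},
\]
and let $\Ra_n$ be generated by the $\Ea(j,I)$ with $(j,I)\in\JJ_n$. Properties (1) and (2) are immediate.

For (3), let $y=\pi x$ with $\pi$ supported in $[-N,N]$. Choose $k<-N$ with $x_k\in A_1$. The ranks of $x$ and $y$ agree outside $[k,N]$. If $j$ exceeds all their ranks in $[k,N]$, the two points have a common $j$-gap $I\supset[k,N]$, and $(x,y)\in\Ea(j,I)$. For a.e.\ $x$, the Borel--Cantelli lemma gives $|I|\le\ell_j$ for all large $j$. For such $j$ we have $(j,I)\in\JJ_n$ when $n$ is large.

It remains to construct $Q$. A site belongs to at most $\ell_j^2$ intervals of length at most $\ell_j$. So \eqref{eq:cost} and the choice of $b_j$ give
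\[
\sum_{\alpha\in\JJ_0}\|1-\Pi_\alpha1\|_2^2\le1.
\]
For a finite set $L\subset\JJ_0$ let $g_L=\big(\prod_{\alpha\in\JJ_0\setminus L}\Pi_\alpha\big)1$, the product being a strong limit, and let $g=g_\emptyset$. These functions are non negative. Commuting projections satisfy ${\rm Id}-\prod\Pi_\alpha\le\sum({\rm Id}-\Pi_\alpha)$, so
\[
\|1-g_L\|_2^2\le\sum_{\alpha\in\JJ_0\setminus L}\|1-\Pi_\alpha1\|_2^2\longrightarrow0\qquad\text{as }L\uparrow\JJ_0.
\]
For $h\ge0$ we have $\Pi_{j,I}h\ge h/|I|!$. Hence $g=\big(\prod_{\alpha\in L}\Pi_\alpha\big)g_L$ is positive wherever $g_L$ is, and so $g>0$ a.e. Every $\Pi_\alpha$ with $\alpha\in\JJ_0$ fixes $g$. Therefore $Q=g^2P/\|g\|_2^2$ is $\Ra_0$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
Let $\FF$ be the $\sigma$-algebra of $\Ra_0$-invariant sets. By Proposition \ref{prop:rel}(1), $T^{-n}\FF$ consists of the $\Ra_n$-invariant sets, so $T^{-1}\FF\subset\FF$. By (2), the coordinates $x_k$ with $k\ge0$ are $\FF$-measurable, so $\FF$ is exhaustive. The measure $Q\circ T$ is invariant under $\Ra_1\supset\Ra_0$. Thus $d(Q\circ T)/dQ$ is a ratio of two $\Ra_0$-invariant measures, and it is $\FF$-measurable.

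It follows that $\tilde\FF$ is exhaustive for $\tilde T$, and the invariant measure is clearly $\sigma$-finite on it. Since $\Ra_0$ preserves $Q$, we have $\tilde\FF=\II(\tilde\Ra_0)$. Conjugating by $T^n$ gives $\tilde T^{-n}\tilde\FF=\II(\tilde\Ra_n)$. By (3), the tail of $\tilde\FF$ is $\II(\tilde\Sa)$. We claim that
\begin{equation}\label{eq:inv}
\II(\tilde\Sa)=\II(\tilde T).
\end{equation}

Let $E\in\II(\tilde T)$, and let $h$ be the conditional expectation of $\one_E$ on $\tilde\FF$. Then $h\circ\tilde T^{-n}$ is its conditional expectation on $\tilde T^n\tilde\FF$, which tends to $\one_E$ a.e.\ by the martingale theorem. By conservativity, $h\circ\tilde T^{-n}$ has $h$ as a limit point a.e. Hence $h=\one_E$ and $E\in\tilde\FF$. Being invariant, $E$ lies in the tail of $\tilde\FF$.

For the other inclusion we form the Maharam extensions with $P$, as we shall do from now on. Let $F$ be regular and $\tilde\Sa$-invariant. By Lemma \ref{lem:rec}(2) choose $k_N<-N$ and $l_N>N$ with $d(P_{k_N},P_{l_N})\to0$. Let $V_N$ be the permutation which fixes the sites in $(k_N,l_N)$, sends $k_N$ to $l_N$, and sends every other $m$ to $m+1$. Then
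\[
d(P,P\circ V_N)\le d(P_{k_N},P_{l_N})+\sum_{|m|>N}\delta_m^2\to0,
\]
so $\log V_N'\to0$ in probability. Since $TV_N$ is a finite permutation, the regular function $F_1=F\circ\tilde T$ satisfies
\[
F_1(V_Nx,\;t+\log V_N'(x))=F(x,t).
\]
Lemma \ref{lem:far}, applied to the law of $(x,V_Nx)$, shows that the left side tends to $F_1(x,t)$ in probability. So $F_1=F$, which proves \eqref{eq:inv}.

If $E$ is in the tail of $\FF$, then $E\times\RR$ is in the tail of $\tilde\FF$. Hence $E$ is $T$-invariant, and it is trivial by Lemma \ref{lem:rec}(3). Finally, if $T$ is of type ${\rm III}_1$ the tail of $\tilde\FF$ is trivial, and if $\tilde T$ is $K$ then it is ergodic because it is conservative.
\end{proof}

\subsection{Convergence of the marginals}

In this subsection $T$ is not of type ${\rm III}_1$. Let $0<s\le1$ be so small that the kernel of the associated flow misses $(0,3s]$. For $a\in A$ and $i\in\ZZ$ define the level sets
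\[
\Lambda_i^\pm(a)=\{n:\ \pm n>0,\ e^{is}\le f_n(a)<e^{(i+1)s}\}.
\]

\begin{lem}\label{lem:levels}
The following function is $P_0$-integrable:
\[
M(a)=\sum_k\Big(\sqrt{f_k(a)}-\sqrt{f_{k+1}(a)}\Big)^2+\sum_\pm\sum_{i\in\ZZ}e^{is}\min\big\{|\Lambda_i^\pm(a)|,|\Lambda_{i+2}^\pm(a)|\big\}.
\]
\end{lem}

\begin{proof}
The first sum has integral $\sum\delta_k^2$. Suppose that the sum with the sign $+$ has infinite integral. The other sign is treated in the same way.

For all $a$, $i$ and $p$, match the $p$-th element $n$ of $\Lambda_i^+(a)$ to the $p$-th element $m$ of $\Lambda_{i+2}^+(a)$, whenever both exist. Let $U_{n,m}$ be the set of $a$ for which $n$ is matched to $m$. These sets are disjoint for fixed $n$, and also for fixed $m$. On $U_{n,m}$ we have $s\le\log(f_m/f_n)\le3s$, and our assumption gives
\[
\sum_{n,m}P_n(U_{n,m})=\infty.
\]
The terms with a given $n$, or with a given $m$, add up to at most $1$. By compactness there is $r\in[s,3s]$ such that, for every $N$, the sum stays infinite when we keep only $n,m>N$ and replace $U_{n,m}$ by
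\[
U^N_{n,m}=U_{n,m}\cap\{|\log(f_m/f_n)-r|\le1/N\}.
\]
For each $N$ select finitely many such pairs with $1\le\sum P_n(U^N_{n,m})\le2$. The sums below run over these pairs.

Let $\pi_{n,m}$ be the cycle which sends $n$ to $m$ and moves the other sites between $n$ and $m$, including $m$, one step towards $n$. Then
\[
\pi_{n,m}'(x)=\frac{f_m(x_n)}{f_n(x_n)}\,Z_{n,m}(x),
\]
where $Z_{n,m}$ depends only on the $x_k$ with $k>N$, $k\ne n$, and $\|\sqrt{Z_{n,m}}-1\|_2^2\le\sum_{k>N}\delta_k^2$. So there are $\epsilon_N\to0$ with $P(|\log Z_{n,m}|>\epsilon_N)\le\epsilon_N$. Let $\kappa_N$ be the sum of the images under $x\mapsto(x,\pi_{n,m}x)$ of the restrictions of $P$ to
\[
\{x:\ x_n\in U^N_{n,m},\ |\log Z_{n,m}(x)|\le\epsilon_N\}.
\]
Its mass is at least $1-\epsilon_N$. The densities of its two marginals are bounded by
\[
\sum\one_{U^N_{n,m}}(x_n)\qquad\text{and}\qquad e^{\epsilon_N}\sum\one_{U^N_{n,m}}(y_m).
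\]
After grouping by $n$, respectively by $m$, each sum is a sum of independent indicators with total mean at most $2e^{3s}$. The densities are therefore bounded in $L^2(P)$, and both parts of Lemma \ref{lem:far} apply.

Let $F$ be regular and $\tilde T$-invariant, and fix $t$. By \eqref{eq:inv}, $|F(y,t+r)-F(x,t)|=O(\epsilon_N+1/N)$ for $\kappa_N$-a.e.\ $(x,y)$. The first part of Lemma \ref{lem:far} gives $\int|F(x,t+r)-F(x,t)|\,d\kappa_N\to0$. The second part then gives $F(x,t+r)=F(x,t)$ a.e. Thus $r$ is in the kernel of the flow, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}(1)]
Put $c=(e^{s/2}-1)^2<1$. Two numbers on opposite sides of $[e^{is},e^{(i+1)s})$ have square roots whose squared difference is at least $ce^{is}$.

\emph{Domination.} Let $n>0$ and choose $i$ with $e^{(i+3)s}\le f_n(a)<e^{(i+4)s}$. If $f_1(a)<e^{is}$, the sequence $f_1(a),\dots,f_n(a)$ either visits both levels $i$ and $i+2$, or jumps over one of them in a single step. In both cases $M(a)\ge ce^{is}$. Hence $f_n\le e^{4s}\max\{f_1,M/c\}$. Negative $n$ are treated in the same way, so $\sup_nf_n\in L^1(P_0)$.

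\emph{Convergence.} Suppose that $\liminf f_n(a)<e^{is}$ and $\limsup f_n(a)>e^{(i+3)s}$ as $n\to\infty$. Then both levels $i$ and $i+2$ are visited infinitely often, or one of them is jumped over infinitely often. In both cases $M(a)=\infty$. Since Lemma \ref{lem:levels} holds for arbitrarily small $s$, the sequence $f_n$ converges a.e.\ as $n\to\infty$, and likewise as $n\to-\infty$. By domination it converges in $L^1$, and the two limits agree by Lemma \ref{lem:rec}(2). Call the limit $f$ and put $\nu=fP_0$.

\emph{Positivity.} It remains to show that $f>0$ a.e. Otherwise there are $H\ge1$ and a set $U$ with $P_0(U)>0$ on which $f_n\to0$, $M\le H$ and $\sup_nf_n\le H$. We shall contradict conservativity. Below, the constants $C$ depend only on $H$ and $s$. Put
\[
D_a(n)=\sum_k\Big(\sqrt{f_k(a)}-\sqrt{f_{k+n}(a)}\Big)^2,
\]
so that $D(n)=\int D_a(n)\,dP_0(a)$. We claim that for $a\in U$ and $0<p,q\le1$,
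\begin{equation}\label{eq:point}
\sum_{n>0:\ f_n(a)\ge p}e^{-qD_a(n)}\le C(pq)^{-2}.
\end{equation}

Choose $i$ with $e^{(i+3)s}\le p<e^{(i+4)s}$. Since $M(a)\le H$, there is $j\in\{i,i+2\}$ with $|\Lambda_j^+(a)|\le He^{-is}$. The set $W=\{k>0:f_k(a)\ge e^{(j+1)s}\}$ is finite and contains every $n$ in the sum. Let
\[
w(n)=\#\{k\in W:k+n\notin W\}.
\]
All but at most $|\Lambda_j^+(a)|$ of the $k$ counted here satisfy $f_{k+n}(a)<e^{js}$. Hence
\[
D_a(n)\ge ce^{is}\big(w(n)-He^{-is}\big)\ge ce^{-4s}p\,w(n)-H.
\]
For each integer $u\ge0$, at most $u^2$ elements $n\in W$ have $w(n)\le u$. This is clear if $|W|\le u$. Otherwise, if $w(n)\le u$, one of the $u+1$ largest elements $k$ of $W$ has $k+n\in W$. So $n$ is one of the at most $u(u+1)/2$ positive differences of these elements. It follows that for $\beta>0$,
\[
\sum_{n\in W}e^{-\beta w(n)}\le\beta\int_0^\infty u^2e^{-\beta u}\,du=2\beta^{-2}.
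\]
Taking $\beta=ce^{-4s}pq$ proves \eqref{eq:point}.

Next let $p_n=P_n(U)$. Fix $0<p<1$ and put $q=p/(2H)$. If $p_n>p$, the set $U_n=\{a\in U:f_n(a)\ge p/2\}$ has $P_0(U_n)\ge q$. So $D(n)$ is at least $q$ times the average of $D_a(n)$ over $U_n$, and Jensen's inequality gives
\[
e^{-D(n)/2}\le\frac1q\int_{U_n}e^{-qD_a(n)/2}\,dP_0(a).
\]
Summing over $n$ and using \eqref{eq:point}, we get $\sum_{n>0:\,p_n>p}e^{-D(n)/2}\le Cp^{-5}$. A dyadic decomposition of the values of $p_n$ now yields
\begin{equation}\label{eq:six}
\sum_{n>0}p_n^6\,e^{-D(n)/2}<\infty.
\end{equation}

Let $E=\{x:x_0,\dots,x_{11}\in U\}$. Apply the Cauchy--Schwarz inequality in these twelve coordinates and $\rho\le e^{-d/2}$ in the others. Since $d\le2$ and $|\sqrt{p_{k+1}}-\sqrt{p_k}|\le\delta_k$, we obtain
\[
\int_E\sqrt{(T^{-n})'}\,dP\le e^{12-D(n)/2}\prod_{k=0}^{11}\sqrt{p_{n+k}}\le C\Big(p_n^6\,e^{-D(n)/2}+\sum_{k=0}^{10}\delta_{n+k}^{12}\Big).
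\]
By \eqref{eq:six} this is summable over $n>0$. As $P(E)>0$, this contradicts \eqref{eq:hopf}.
\end{proof}

\subsection{The associated flow}

We need two results on random walks. Part (1) of the next lemma is of a classical kind, see \cite{Or}. Both parts are proved by an integration by parts as in Stein's method.

\begin{lem}\label{lem:conc}
Let $\xi_1,\xi_2,\dots$ be independent, with a non trivial tail boundary flow. The following hold for every sufficiently small $\epsilon>0$.
\begin{enumerate}
\item Let $c_n=\EE(\xi_n\mid|\xi_n|\le\epsilon)$, with $c_n=0$ if this event is null, and let $w_n=(\xi_n-c_n)\one_{\{|\xi_n|\le\epsilon\}}$. Then $\sum_n\EE w_n^2<\infty$.
\item Suppose that $\PP(\xi_n\ne0)\to0$, and partition $\RR$ into intervals $J$ of length $\epsilon$. There are points $t_J\in\bar J$ with
\[
\sum_n\sum_J\EE\big[(\xi_n-t_J)^2;\ \xi_n\in J\setminus\{0\}\big]<\infty.
\]
\end{enumerate}
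\end{lem}

\begin{proof}
Smoothing and rescaling a non constant harmonic sequence, we obtain one with $|h_n|,|h_n'|,|h_n''|\le1$ for all $n$, and $h_N'(t_0)=\beta>0$ for some $N$ and $t_0$. Let $B\subset(N,\infty)$ be a finite set of indices and $S=\sum_{n\in B}\xi_n$. Averaging a later $h_n$ over the steps outside $B$ gives a function $G$ with
\[
|G|,|G'|,|G''|\le1,\qquad \EE G'(S)=\beta.
\]
Let $\epsilon\le\beta/6$. In each part we bound a quantity $\sigma$ independently of $B$. All indices run over $B$.

(1) Put $\sigma^2=\sum\EE w_n^2$. We have $\EE w_n=0$ and $|w_n|\le2\epsilon$. Where $w_n\ne0$ we have $S-w_n=S-\xi_n+c_n$, so $\EE[G(S-w_n)w_n]=0$. Taylor's formula gives
\[
\big|\EE[G(S)w_n]-\EE[G'(S)w_n^2]\big|\le\epsilon\,\EE w_n^2.
\]
Also $\EE|\sum w_n|\le\sigma$ and $\Var(\sum w_n^2)\le4\epsilon^2\sigma^2$. Summing over $n$ yields $\beta\sigma^2\le\sigma+2\epsilon\sigma+\epsilon\sigma^2$, so $\sigma$ is bounded.

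(2) We may restrict to indices so large that $q_n=\PP(\xi_n\ne0)\le\epsilon$. Let $m_n$ be the law of $\xi_n$ restricted to $\RR\setminus\{0\}$, and let $m=\sum m_n$. Ignoring the intervals with $m(J)=0$, set
\[
\Theta_{n,l}=\sum_J\frac{m_n|_J\otimes m_l|_J}{m(J)},\qquad
\sigma^2=\frac12\sum_{n,l}\int(y-z)^2\,d\Theta_{n,l}=\sum_J\min_{t\in\bar J}\int_J(y-t)^2\,dm(y).
\]
For $y\in J\setminus\{0\}$ put
\[
g_l(y)=\frac1{m(J)}\int_J(y-z)\,dm_l(z),\qquad \gamma(y)=\frac1{2m(J)}\int_J(y-z)^2\,dm(z),
\]
and let $g_l(0)=\gamma(0)=0$. Then $\Gamma=\sum\gamma(\xi_n)$ has mean $\sigma^2$ and variance at most $\epsilon^2\sigma^2$. Define
\[
Y_l=\frac{\one_{\{\xi_l=0\}}}{1-q_l},\qquad Y_{n,l}=\begin{cases}Y_l,&l\ne n,\\1,&l=n,\end{cases}\qquad \Psi=\sum_{n,l}g_l(\xi_n)Y_{n,l}.
\]
Let $S_{n,l}$ be the sum of the steps indexed by $B\setminus\{n,l\}$. By independence, and then by the symmetry between $(n,y)$ and $(l,z)$,
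\begin{align*}
\EE[G(S)\Psi]&=\sum_{n,l}\int(y-z)\,\EE G(S_{n,l}+y)\,d\Theta_{n,l}\\
&=\frac12\sum_{n,l}\int(y-z)\,\EE\big[G(S_{n,l}+y)-G(S_{n,l}+z)\big]\,d\Theta_{n,l}.
\end{align*}
The last expectation differs from $(y-z)\EE G'(S_{n,n}+y)$ by at most $3\epsilon|y-z|$, because $|y-z|\le\epsilon$ and $\PP(S_{n,l}\ne S_{n,n})\le\epsilon$. Therefore $|\EE[G(S)\Psi]-\EE[G'(S)\Gamma]|\le3\epsilon\sigma^2$, and
\begin{equation}\label{eq:stein}
\beta\sigma^2\le\EE|\Psi|+\epsilon\sigma+3\epsilon\sigma^2.
\end{equation}

The same identity with $1$ in place of $G$ gives $\EE\Psi=0$. To bound the variance, put
\[
\Psi_k=\sum_lg_l(\xi_k)Y_{k,l}+(Y_k-1)\sum_{n\ne k}g_k(\xi_n).
\]
The difference $\Psi-\Psi_k$ does not depend on $\xi_k$, so the Efron--Stein inequality gives $\Var\Psi\le\sum_k\EE\Psi_k^2$. Since $Y_{k,l}\le2$ and $\sum_l|g_l|\le\sqrt{2\gamma}$, the first term of $\Psi_k$ has second moment at most $8\EE\gamma(\xi_k)$. Since $\EE(Y_k-1)^2\le1$, the second term has second moment at most
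\[
\int g_k^2\,dm+\Big(\int|g_k|\,dm\Big)^2\le(1+q_k)\sum_n\int(y-z)^2\,d\Theta_{n,k}\le4\EE\gamma(\xi_k).
\]
Here we used the Cauchy--Schwarz inequality, the bound $m_k(J)\le m(J)$, and the fact that $\sum_n\Theta_{n,k}$ has mass $q_k$. Thus $\EE\Psi^2\le24\sigma^2$, and \eqref{eq:stein} gives $\sigma\le12/\beta$.

Let $B$ increase and pass to a subsequence along which the minimizing point converges in every $\bar J$. By Fatou's lemma the limits $t_J$ have the required property.
\end{proof}

\begin{prop}\label{prop:poisson}
Let $\xi_1,\xi_2,\dots$ be independent and tend to $0$ in probability. If
\begin{equation}\label{eq:dom}
\sum_{i\in\ZZ}\sup_n\PP(i\le\xi_n<i+1)<\infty,
\end{equation}
then their tail boundary flow is a Poisson flow.
\end{prop}

\begin{proof}
We may assume that the flow is non trivial. By Lemma \ref{lem:conc}(1) and Fact \ref{fact:stable}, it is unchanged when $\xi_n$ is replaced by
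\[
\xi_n-c_n-w_n=(\xi_n-c_n)\one_{\{|\xi_n|>\epsilon\}}.
\]
This is a uniformly bounded perturbation, so it preserves \eqref{eq:dom}. We may therefore assume that $\PP(\xi_n\ne0)\to0$. By Lemma \ref{lem:conc}(2), with a new $\epsilon$, the flow is also that of the steps
\[
\zeta_n=\sum_Jt_J\one_{\{\xi_n\in J\setminus\{0\}\}}.
\]

Let $p_{n,J}=\PP(\xi_n\in J\setminus\{0\})$. By \eqref{eq:dom} and dominated convergence, $\sum_J\sup_{n>N}p_{n,J}\to0$ as $N\to\infty$. Choose $N_1<N_2<\cdots$ so that this sum is at most $4^{-i}$ for $N=N_i$. For each $J$, count the $n\in(N_i,N_{i+1}]$ with $\xi_n\in J\setminus\{0\}$. By Lemma \ref{lem:app} in the appendix, the joint law of these counts is within $2^{-i}$, in total variation, of that of independent Poisson variables with the same means. So the law of $\sum_{N_i<n\le N_{i+1}}\zeta_n$ is within $2^{-i}$ of a compound Poisson law. Group the steps in these blocks and apply Fact \ref{fact:stable}.
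\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}(2) and (3)]
Put $u_n=\log(dP_n/d\nu)$, so that $\xi_n=-u_n(x_n)$, and let $S_N=\sum_{|n|\le N}\xi_n$. We first identify the flow by a Hewitt--Savage argument; compare \cite{BKV,BV1}.

A finite permutation $\pi$ satisfies $\log\pi'(x)=S_N(x)-S_N(\pi x)$ for all large $N$. So $\tilde\pi$ preserves $t+S_N$ for large $N$. By \eqref{eq:inv}, every tail function of the walk is $\tilde T$-invariant.

Conversely, let $F$ be regular and $\tilde T$-invariant. Fix $k$ and put $\Phi(x,t)=F(x,t+u_k(x_k))$. Let $\tau_m$ be the transposition of $k$ and $m$. By \eqref{eq:inv},
\[
\Phi\big(\tau_mx,\;t+u_m(x_k)-u_m(x_m)\big)=\Phi(x,t).
\]
Let $P^*\sim P$ be obtained by replacing $P_k$ with $\nu$. By part (1), as $m\to\infty$ we have $d(P^*,P^*\circ\tau_m)\to0$, and $u_m(x_k)$ and $u_m(x_m)$ tend to $0$ in $P^*$-probability. Hence for every $t$,
\[
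0=\lim_m\int|\Phi(\tau_mx,t)-\Phi(x,t)|\,dP^*=\iint|\Phi(x^{a},t)-\Phi(x,t)|\,d\nu(a)\,dP^*(x),
\]
where $x^a$ is $x$ with its $k$-th symbol replaced by $a$. The second equality is clear for a function of finitely many coordinates, and follows in general by approximation in $L^1(P^*)$. So $\Phi$ does not depend on $x_k$.

It follows that $F(x,t-S_N(x))$ does not depend on any $x_k$ with $|k|\le N$. The conditional expectation of $F$ given $t$ and these coordinates is therefore a function of $t+S_N$. By the martingale theorem, $F$ is a tail function of the walk. This identifies the associated flow with the tail boundary flow.

By part (1), $g^*=\sup_ne^{u_n}$ is $\nu$-integrable and $u_n\to0$ a.e. Thus $\xi_n\to0$ in probability, and
\[
\sum_i\sup_nP(i\le\xi_n<i+1)\le\sum_ie^{-i}\,\nu(g^*>e^{-i-1})<\infty.
\]
Proposition \ref{prop:poisson} completes the proof of (2).

For (3), take $\epsilon$ as in Lemma \ref{lem:conc}. Uniform convergence gives $|\xi_n|\le\epsilon$ for large $|n|$, so the variances of these $\xi_n$ are summable. Since $\EE e^{\xi_n}=1$, for such $n$ we have
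\[
d(P_n,\nu)=\EE\big(e^{\xi_n/2}-1\big)^2\le\Var\big(e^{\xi_n}\big)\le e^{2\epsilon}\Var\xi_n.
\]
Kakutani's theorem gives $P\sim\nu^\ZZ$.
\end{proof}

\section{Examples}

\subsection{Shifts which are not half stationary}

On two symbols let $P_k(0)=\frac12+c(1+|k|)^{-1/2}$, where $0<c\le\frac14$. Then
\[
\sum_k\big(P_{k+n}(0)-P_k(0)\big)^2=O\big(c^2\log(2+|n|)\big),
\]
so for small $c$ the shift is conservative by \cite[Prop.~4.1]{VW}. By Kakutani's theorem, $P$ is not equivalent to a product measure which is stationary on either half line. The Maharam extension is $K$ by Corollary \ref{cor:finite}. The same conclusion holds for every conservative shift on two symbols with $P_k(0)\to0$, such as those of \cite[Theorem E]{BV1}.

\subsection{The change of measure is needed}

One cannot always take $Q=P$ in Theorem \ref{thm:K}. Let $(\theta_k)_{k\in\ZZ}$ enumerate the numbers $5^{-i}$, $i\ge1$, and on two symbols let $P_k(1)/P_k(0)=e^{\theta_k}$. Then $P$ is equivalent to fair coin tossing, and
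\[
\log T'(x)=\text{const}+\sum_k\theta_k(x_{k+1}-x_k).
\]
This number determines every non constant sequence $x$. So $\BB$ is the only $\sigma$-algebra for which $T'$ is measurable.

\subsection{Countable alphabets}

Corollary \ref{cor:finite} does not extend to countable alphabets, by \cite{KS1,BV1}. The type ${\rm III}_\lambda$ examples of \cite{KS1} are even half stationary, and their densities are step functions, so they reduce to a countable alphabet. Thus the extension to countable alphabets sketched in \cite[Section 3.4]{Kos} does not hold as stated there. Theorems \ref{thm:K} and \ref{thm:flow} take its place.

\section{Appendix}

We prove the Poisson approximation used in Proposition \ref{prop:poisson}. Bounds of this kind are due to Roos \cite{Ro}. The proof below is a multivariate form of the Charlier--Parseval method of \cite{ZH}.

\begin{lem}\label{lem:app}
Consider finitely many independent trials and countably many boxes $J$. Trial $n$ puts one ball in box $J$ with probability $p_{n,J}$, and puts no ball with the remaining probability. Suppose that $\theta=\sum_J\max_np_{n,J}<1$. Then the joint law of the box counts is within $\frac12\sqrt{\theta/(1-\theta)}$, in total variation, of the law of independent Poisson variables with means $\lambda_J=\sum_np_{n,J}$.
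\end{lem}

\begin{proof}
It suffices to treat finitely many boxes, all with $\lambda_J>0$. Let $\phi$ be the density of the law of the counts with respect to the Poisson law. Define the Charlier polynomials $C_\alpha$, indexed by multi-indices, by
\[
\prod_Je^{-\lambda_Jz_J}(1+z_J)^{k_J}=\sum_\alpha C_\alpha(k)z^\alpha.
\]
They form an orthogonal basis for the Poisson law, with $\|C_\alpha\|_2^2=\lambda^\alpha/\alpha!$. Writing $L_n(z)=\sum_Jp_{n,J}z_J$, independence of the trials gives
\[
\sum_\alpha\langle\phi,C_\alpha\rangle z^\alpha=\prod_n(1+L_n(z))e^{-L_n(z)}.
\]
Let the $z_J$ be independent rotation invariant complex Gaussians with $\EE|z_J|^2=1/\lambda_J$. The monomials $z^\alpha$ are orthogonal, with $\EE|z^\alpha|^2=\alpha!/\lambda^\alpha$. Parseval's identity and the inequality $|(1+w)e^{-w}|^2\le e^{|w|^2}$ give
\[
\|\phi\|_2^2=\EE\prod_n\big|(1+L_n(z))e^{-L_n(z)}\big|^2\le\EE\exp\sum_n|L_n(z)|^2.
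\]
In the standardized variables $\sqrt{\lambda_J}z_J$, the Hermitian form in the exponent has eigenvalues $a_i\ge0$ with $\sum a_i=\sum_{n,J}p_{n,J}^2/\lambda_J\le\theta$. The right side is therefore $\prod(1-a_i)^{-1}\le(1-\theta)^{-1}$. Hence $\|\phi-1\|_1^2\le\|\phi\|_2^2-1\le\theta/(1-\theta)$.
\end{proof}

\end{document}
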